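\documentclass[a4paper,reqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tpi}{\widetilde{\pi}}

\title{The Multiplicity One Problem for Siegel Cusp Forms on $\GSp_{2n}$}
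\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A cuspidal representation of $\GL_n$ occurs exactly once in the space of cusp forms (see \cite{Sha}). For other groups this can fail, as was found by Labesse and Langlands for inner forms of $\SL_2$ and by Blasius for $\SL_n$ with $n\geq 3$ (see \cite{LL} and \cite{Bla}). The examples of Blasius come from global parameters which are conjugate in the dual group at every place without being conjugate. This phenomenon was studied further in \cite{Lar} and \cite{Lap}.

Siegel modular forms of degree $n$, together with their Hecke operators, live on the group $\GSp_{2n}$. Multiplicity one for $\GSp_4$ is part of the classification announced in \cite{Art04} and proved in \cite{GT}. For $n\geq 3$ the dual group $\GSpin_{2n+1}$ does admit homomorphisms which are conjugate element by element but not conjugate. This is due to Larsen for $n\geq 4$. For $n=3$ such homomorphisms were classified by Chenevier and Gan in \cite{CG}, who also ruled them out for certain Galois representations.

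In \cite{Xu18}, Xu expressed the multiplicity of a representation of $\GSp_{2n}$ with generic Arthur parameter as the index of one group of quadratic characters in another, and asked when this multiplicity is one (see \cite[\S5]{Xu18}). The best answer known to us in arbitrary degree is that of Kret and Shin, who prove multiplicity one for cohomological cuspidal representations having a Steinberg component (see \cite[Theorem B]{KS}). They remark that it should not be expected to hold once all hypotheses are dropped.

In this article we answer Xu's question in cohomological weight, over every totally real field and with no condition at the finite places. For forms of general type, meaning those whose transfer to $\GL_{2n+1}$ is cuspidal, the answer depends on the prime factorization of $2n+1$. Multiplicity one holds for all such forms if and only if $2n+1$ is squarefree. It therefore fails in the degrees $4,12,13,22,24,\ldots$, and it does so already for holomorphic Siegel cusp forms of weight $n+1$ over $\Q$. We determine all the multiplicities which occur. When endoscopic and non-tempered forms are allowed as well, we show that multiplicity one holds if and only if $n\leq 3$, and that the largest multiplicity grows exponentially with $n$. In this second setting we find the exact maximum only for $n\leq 4$.

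\section{Notation}

Throughout, $F$ is a totally real number field with ring of adeles $\A$. The absolute Galois group of a field $M$ is written $\Gamma_M$. A \emph{quadratic character} is a character of order at most two, and we identify Galois and Hecke characters of finite order by class field theory. Whenever a prime $\ell$ has been chosen we fix an isomorphism $\Ql\cong\C$.

Fix $n\geq 1$ and put $N=2n+1$, $\tG=\GSp_{2n}$ and $G=\Sp_{2n}$. Let $\lambda:\tG\to\mathbb{G}_m$ be the similitude character. We set
\begin{equation}
e(N):=\sum_p\left\lfloor \frac{v_p(N)}{2}\right\rfloor .
\end{equation}
This is the number of prime factors, counted with multiplicity, of the largest integer whose square divides $N$.

Let $\tpi$ be an irreducible unitary representation of $\tG(\A)$ whose central character $\zeta$ is trivial on $F^\times$. We write $m(\tpi)$ for its multiplicity in $L^2_{\mathrm{disc}}(\tG(F)\backslash\tG(\A),\zeta)$ and call $\tpi$ \emph{discrete} if $m(\tpi)>0$. We use the same language for $G$. The group of \emph{self-twists} of $\tpi$ is
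\begin{equation}
Y(\tpi):=\{\omega:\A^\times/F^\times\to\{\pm1\}\ :\ \tpi\otimes(\omega\circ\lambda)\cong\tpi\}.
\end{equation}

By \cite[Theorem 1.5.2]{Art13}, the Satake parameters of a discrete representation $\pi$ of $G(\A)$ determine an Arthur parameter
\begin{equation}
\psi=\Pi_1[b_1]\boxplus\cdots\boxplus\Pi_r[b_r].
\end{equation}
Here $\Pi_i$ is a self-dual cuspidal representation of $\GL_{N_i}(\A)$, of orthogonal type if $b_i$ is odd and of symplectic type if $b_i$ is even. The summands are distinct, $\sum N_ib_i=N$, and the product of the central characters of the $\Pi_i$ is trivial. We call $\psi$ \emph{generic} if all $b_i$ equal $1$.

The group $S_\psi\subset\SO_N(\C)$ consists of the tuples $s\in\{\pm1\}^r$ with $\prod s_i^{N_ib_i}=1$. Each member $\pi$ of the global packet of $\psi$ carries a character $\langle-,\pi\rangle=\prod_v\langle-,\pi_v\rangle$ of $S_\psi$. The part of the discrete spectrum attached to $\psi$ is the sum of those members for which this character equals a certain character $\epsilon_\psi$, which is trivial if $\psi$ is generic.

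For $s\in S_\psi$ let $\eta_s$ be the product of the central characters of the $\Pi_i$ with $s_i=-1$, and put
\begin{equation}
X(\psi):=\{\eta_s: s\in S_\psi\}.
\end{equation}
Since $N$ is odd, this is the group generated by the central characters of all the $\Pi_i$.

The restriction to $G(\A)$ of a discrete $\tpi$ has a discrete constituent (see the proof of Proposition \ref{bound}), and all its constituents have the same Satake parameters at almost all places. The resulting $\psi$ is called the \emph{parameter of $\tpi$}.

\section{Statement of main results}

We consider the following conditions on a discrete representation $\tpi$ of $\tG(\A)$:
\begin{itemize}[leftmargin=2cm,labelsep=.4cm]
\item[\textbf{(Reg)}] At every real place, the restriction of $\tpi_v$ to $\Sp_{2n}(\R)$ has the infinitesimal character of a finite-dimensional representation.
\item[\textbf{(GT)}] The parameter of $\tpi$ is a single cuspidal representation of $\GL_N(\A)$.
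\end{itemize}
All cohomological representations satisfy \textbf{(Reg)}. Those satisfying \textbf{(GT)} are said to be of \emph{general type}.

A \emph{weight} $k$ is a choice, for each real place $v$, of integers $k_{v,1}\geq\cdots\geq k_{v,n}\geq n+1$. We say that $\tpi$ is \emph{holomorphic of weight $k$} if, for each real $v$, the restriction of $\tpi_v$ to $\Sp_{2n}(\R)$ contains the holomorphic discrete series with infinitesimal character $(k_{v,1}-1,\ldots,k_{v,n}-n)$. These are the representations generated by Hilbert--Siegel cusp forms of weight $k$. They satisfy \textbf{(Reg)}. As they are tempered at infinity, all their copies in the discrete spectrum are cuspidal by \cite{Wal}.

Our first result lists the multiplicities of forms of general type:

\begin{thm}\label{mainA}
Let $F$ be any totally real field and let $n\geq 1$.
\begin{enumerate}
\item If $\tpi$ is discrete and satisfies \textbf{\emph{(Reg)}} and \textbf{\emph{(GT)}}, then $m(\tpi)$ divides $2^{e(N)}$.
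\item For every $j$ with $0\leq j\leq e(N)$ there is a cuspidal $\tpi$ satisfying \textbf{\emph{(GT)}}, holomorphic of weight $(n+1,\ldots,n+1)$ at every real place, with $m(\tpi)=2^j$.
\end{enumerate}
In particular, multiplicity one holds for all representations satisfying \textbf{\emph{(Reg)}} and \textbf{\emph{(GT)}} if and only if $2n+1$ is squarefree.
\end{thm}

Our second result allows an arbitrary Arthur parameter:

\begin{thm}\label{mainB}
Let $F$ be any totally real field and let $n\geq 1$.
\begin{enumerate}
\item If $\tpi$ is discrete and satisfies \textbf{\emph{(Reg)}}, then $m(\tpi)=1$ when $n\leq 3$, and $m(\tpi)\leq 2^{n-2}$ when $n\geq 4$.
\item If $n\geq 4$, then for every weight $k$ there is a cuspidal $\tpi$, holomorphic of weight $k$, with $m(\tpi)=2^{\lfloor n/2\rfloor}$.
\end{enumerate}
\end{thm}

The first part of each theorem is proved in \S\ref{uppersec}, and the second in \S\ref{examplesec}.

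\section{Multiplicities and self-twists}

The link between $m(\tpi)$ and $Y(\tpi)$ is provided by the following results of Xu.

\begin{thm}[{\cite[Proposition 1.7, Corollary 4.2, Lemma 5.3]{Xu18}}]\label{xu}
\leavevmode
\begin{enumerate}
\item If $\tpi$ is discrete with generic parameter $\psi$, then $m(\tpi)=[Y(\tpi):X(\psi)]$.
\item Let $\phi_v$ be a bounded $L$-parameter of $G(F_v)$, viewed as an $N$-dimensional orthogonal representation. Let $\tpi_v$ be an irreducible representation of $\tG(F_v)$ whose restriction meets the packet of $\phi_v$. Then $\tpi_v\otimes(\det U\circ\lambda)\cong\tpi_v$ for every non-degenerate subrepresentation $U$ of $\phi_v$.
\item Every discrete representation of $G(\A)$ is a constituent of the restriction of a discrete representation of $\tG(\A)$.
\end{enumerate}
\end{thm}

Xu states the first two parts in terms of a map $\alpha$, which sends an element $s$ of the centralizer of a parameter to the commutator of their lifts to $\GSpin_N$. Suppose that $s$ is an involution with $(-1)$-eigenspace $U$. It lifts to the Clifford product of an orthonormal basis of $U$, and so $\alpha(s)=\det U$. A non-degenerate subrepresentation of odd dimension has the same determinant as its orthogonal complement. This gives the formulation above.

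For non-generic parameters we only need an inequality. The counting argument which gives it goes back to \cite{LL} (see also \cite{HS}).

\begin{prop}\label{bound}
Let $\tpi$ be discrete with parameter $\psi$, and assume \textbf{\emph{(Reg)}}. Then $X(\psi)\subset Y(\tpi)$ and $m(\tpi)\leq[Y(\tpi):X(\psi)]$.
\end{prop}

\begin{proof}
The restriction of each $\tpi_v$ to $G(F_v)$ is multiplicity free. At finite places this is proved in \cite{AP}. At real places it holds because $\R^\times G(\R)$ has index two in $\tG(\R)$. Thus $\tG(\A)$ acts transitively on the set $O$ of constituents of $\tpi|_{G(\A)}$, with stabilizer $\lambda^{-1}(B)$ for an open subgroup $B\subset\A^\times$ containing the squares. By Clifford theory, $Y(\tpi)$ is the character group of the finite group $\A^\times/F^\times B$. The latter acts simply transitively on $O/\tG(F)$.

Let $\iota$ be an equivariant map from $\tpi$ to the discrete spectrum. Restricting smooth functions to $G(\A)$ gives, for each $\pi\in O$, an equivariant map $\iota_\pi$ from the smooth vectors of $\pi$ to functions on $G(F)\backslash G(\A)$. These functions are square integrable, because $\tG(F)\A^\times G(\A)K$ is open in $\tG(\A)$ for every compact open subgroup $K$ of the finite adelic points.

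For $\gamma\in\tG(F)$ we have $\iota(\gamma\varphi)(g)=\iota(\varphi)(\gamma^{-1}g\gamma)$, so $\iota_\pi$ determines $\iota_{\gamma\pi}$. If all $\iota_\pi$ vanish, then every smooth function in the image of $\iota$ vanishes at the identity, and hence $\iota=0$. It follows that
\begin{equation}\label{count}
m(\tpi)\leq\sum_{\pi\in O/\tG(F)}m(\pi).
\end{equation}
Up to this point we have not used \textbf{(Reg)}.

By \textbf{(Reg)}, each $\Pi_i$ is a twist of a regular algebraic, essentially self-dual representation. It is therefore tempered at every place (see \cite{Car} and \cite[Theorem 2.1.1]{BLGGT}). The local packets of $\psi$ are multiplicity free. This is \cite{Moe} at the finite places. At the real places they are Adams--Johnson packets, and it is \cite{AMR}. So each $m(\pi)$ in \eqref{count} is at most one.

Let $s\in S_\psi$ and let $G'$ be the corresponding endoscopic group. For every place $v$, \cite[Theorem 2.2.1]{Art13} gives the character identity
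\begin{equation}
f^{G'}(\psi'_v)=\sum_{\pi_v}\langle s_\psi s,\pi_v\rangle\tr\pi_v(f),
\end{equation}
where $\pi_v$ runs over the local packet and $s_\psi$ is the image of $-1$ under the Arthur $\SL_2$. Conjugating $f$ by $g\in\tG(F_v)$ multiplies its transfer $f^{G'}$ by $\eta_{s,v}(\lambda(g))$ (see \cite[\S3]{Xu16}). We apply this to the elements $1$ and $s$ and use the linear independence of characters. It shows that $\tG(F_v)$ preserves the packet and that
\begin{equation}
\langle s,\pi_v^g\rangle=\eta_{s,v}(\lambda(g))\,\langle s,\pi_v\rangle .
\end{equation}
Hence $\eta_s$ is trivial on $B$, that is, $X(\psi)\subset Y(\tpi)$. Moreover, if $\pi$ and $\pi^g$ are both discrete, then both have character $\epsilon_\psi$, and so $X(\psi)$ annihilates $\lambda(g)$. At most $[Y(\tpi):X(\psi)]$ terms of \eqref{count} are therefore non-zero.
\end{proof}

Self-twists can be detected on the Galois side as follows:

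\begin{lem}\label{cheb}
Let $\tpi$ be discrete with parameter $\psi$. Let $\rho:\Gamma_F\to\GL_N(\Ql)$ be a continuous representation which, at almost all places, is unramified with Frobenius eigenvalues given by the Satake parameter of $\psi$. If $\omega\in Y(\tpi)$ and $\gamma\in\Gamma_F$ satisfy $\omega(\gamma)=-1$, then $\det(1+\rho(\gamma))=0$.
\end{lem}

\begin{proof}
Let $v$ be a place outside a suitable finite set, with $\omega(\mathrm{Frob}_v)=-1$. The Satake parameter $c\in\GSpin_N(\C)$ of $\tpi_v$ is then conjugate to $-c$, so its trace in the spin representation is zero. This trace is a non-zero multiple of $\prod_i(1+t_i)$, where $1,t_1^{\pm1},\ldots,t_n^{\pm1}$ are the eigenvalues of $c$ in the standard representation. So the claim holds for $\gamma=\mathrm{Frob}_v$, and it follows in general from the Chebotarev density theorem.
\end{proof}

\section{Proof of the upper bounds}\label{uppersec}

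Let $V$ be a non-degenerate quadratic space of dimension $N$ over $\Ql$. Let $H\subset\SO(V)$ be a reductive subgroup, possibly disconnected, with maximal torus $T$. We write $X(H)$ for the group generated by the determinants of the non-degenerate subrepresentations of $V$, and we put
\begin{equation}
Y(H):=\{\omega:H/H^\circ\to\{\pm1\}\ :\ \omega(h)=1\text{ whenever }\det(1+h)\neq0\}.
\end{equation}
An orthogonal transformation of determinant $-1$ has $-1$ as an eigenvalue, so $X(H)\subset Y(H)$. We use two conditions on $H$:
\begin{itemize}[leftmargin=2cm,labelsep=.4cm]
\item[\textbf{(MF)}] Every weight of $T$ on $V$ has multiplicity one.
\item[\textbf{(CM)}] If $H^\circ=T$ and every weight on $V$ is $H$-conjugate to its negative, then some element of $H$ acts on $T$ by inversion.
\end{itemize}

\begin{prop}\label{group}
Suppose that $H$ satisfies \textbf{\emph{(MF)}}.
\begin{enumerate}
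\item If $V$ is irreducible, then $|Y(H)|\leq 2^{e(N)}$.
\item If $n\geq 3$, then $[Y(H):X(H)]\leq 2^{n-2}$.
\item If $n\leq 3$ and $H$ satisfies \textbf{\emph{(CM)}}, then $Y(H)=X(H)$.
\end{enumerate}
\end{prop}

The third part should be regarded as a variant of the application to $\GSpin_7$-valued Galois representations in \cite[\S\S9--10]{CG}. We give a direct proof of the form that we need. We first deduce the upper bounds from the proposition.

\begin{proof}[Proof of Theorem \ref{mainA}(1) and Theorem \ref{mainB}(1)]
Let $\psi=\boxplus\,\Pi_i[b_i]$ be the parameter of $\tpi$. By \textbf{(Reg)}, the representation $\Pi_i|\det|^{(N_i-b_i)/2}$ is regular algebraic and polarizable. By \cite[Theorem 2.1.1]{BLGGT}, there is for each $\ell$ a semisimple de Rham representation $\rho_i$ of $\Gamma_F$ whose Frobenius eigenvalues are the Satake parameters of $\Pi_i|\det|^{(1-b_i)/2}$.

By \cite[Theorem 1.7]{PTay}, there are a CM coefficient field $M_i$ and a set of rational primes of density one above which $\rho_i$ is irreducible at every conjugation-invariant prime of $M_i$. Choose $\ell$ in all of these sets, with Frobenius equal to complex conjugation in the Galois closure of the compositum of the $M_i$. Then every $\rho_i$ is irreducible. Put
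\begin{equation}
\rho:=\bigoplus_i\bigoplus_{a=0}^{b_i-1}\rho_i(a).
\end{equation}
The Frobenius eigenvalues of $\rho$ are the Satake parameters of $\psi$, and its Hodge--Tate weights at each embedding are distinct by \textbf{(Reg)}.

The summands are therefore pairwise non-isomorphic, and $\rho_i(a)$ is dual to $\rho_i(b_i-1-a)$. The self-dual summands are the $\rho_i((b_i-1)/2)$ with $b_i$ odd. They are orthogonal by \cite{BC}, and their determinants are the central characters of the $\Pi_i$. So $\rho$ takes values in a group $\SO(V)$. The Zariski closure $H$ of its image is reductive, and $X(H)=X(\psi)$. Under \textbf{(GT)} the space $V$ is irreducible.

By \cite{Sen}, after extension of scalars the Lie algebra of $H$ contains an operator whose eigenvalues are the Hodge--Tate weights. This gives \textbf{(MF)}.

To check \textbf{(CM)}, assume its hypothesis and let $L$ be the fixed field of $\rho^{-1}(T)$. Each weight $\mu$ of $T$ on $V$ defines a de Rham character of $\Gamma_L$, hence an algebraic Hecke character of $L$. Its motivic weight is additive in $\mu$ and invariant under $H$, and so it is zero. The infinity type of an algebraic Hecke character factors through the largest CM or totally real subfield of $L$. Consequently, for a complex conjugation $c\in\Gamma_F$, the character of $\Gamma_L$ defined by $\mu+c\mu$ has finite order. Thus $c\mu=-\mu$, and $\rho(c)$ inverts $T$.

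Finally, let $\omega\in Y(\tpi)$. By Lemma \ref{cheb}, the function $(h,z)\mapsto(1-z)\det(1+h)$ vanishes on the Zariski closure of $(\rho,\omega)(\Gamma_F)$ in $H\times\{\pm1\}$. This closure does not contain $(1,-1)$, so it is the graph of an element of $Y(H)$. Hence
\begin{equation}\label{YinY}
Y(\tpi)\subset Y(H).
\end{equation}
Theorem \ref{mainA}(1) now follows from Theorem \ref{xu}(1) and Proposition \ref{group}(1). Theorem \ref{mainB}(1) follows from Proposition \ref{bound} and the other two parts of Proposition \ref{group}.
\end{proof}

For the rest of this section we assume \textbf{(MF)}. The weights of $V$ are then $0,\pm e_1,\ldots,\pm e_n$. Let $W$ be the image of $N_H(T)$ in the group of signed permutations of the $e_i$, and let $W^\circ\subset W$ be the Weyl group of $H^\circ$. An element $w\in W$ permutes the $n$ pairs $\{\pm e_i\}$. We call the cycle through $\{\pm e_i\}$ \emph{negative} if some power of $w$ sends $e_i$ to $-e_i$. We fix a cocharacter of $T$ on which no $e_i$ vanishes, and we let $x$ be the set of the $n$ weights which are positive on it.

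\begin{lem}\label{signed}
Every $\omega\in Y(H)$ is determined by its restriction to $N_H(T)$, and this restriction factors through $W$. Moreover, $\omega(w)=1$ if $wx=x$, and also if $w$ is an involution without negative cycles.
\end{lem}

\begin{proof}
The first assertion holds because $H=H^\circ N_H(T)$. Let $h\in N_H(T)$ have image $w$ of one of the two given kinds. Then $w$ has no negative cycles. So $h$ preserves two maximal isotropic subspaces, in duality, which together span the non-zero weight spaces. It therefore acts on the zero weight line by $\det h=1$.

For $t\in T$ we obtain
\begin{equation}
\det(1+ht)=2\prod_C\bigl(1+a_C\,e_C(t)\bigr).
\end{equation}
Here $C$ runs over the orbits of $w$ on the non-zero weights, $e_C$ is the sum of the weights in $C$, and $a_C$ is a constant. In the first case $C$ lies in $x$ or in $-x$. In the second case $C$ consists of one weight, or of two weights which are not opposite. In both cases $e_C\neq0$. Thus $\det(1+ht)\neq0$ for some $t$, and $\omega(h)=\omega(ht)=1$. The case $w=1$ shows that $\omega$ factors through $W$.
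\end{proof}

Since $V$ is multiplicity free, it decomposes uniquely as $V_0\oplus V_1\oplus\cdots\oplus V_k$, where the $V_i$ are the minimal non-degenerate subrepresentations and $V_0$ contains the zero weight. Each $V_i$ is irreducible or is the sum of two isotropic subrepresentations. Let $n_i$ be the number of pairs of non-zero weights in $V_i$, and let $x_i$ be the set of weights of $V_i$ lying in $x$. For $i\geq1$, the set $x_i$ spans a maximal isotropic subspace of the even-dimensional space $V_i$. Hence, for $h\in N_H(T)$ with image $w$,
\begin{equation}\label{det}
\det(h\mid V_i)=(-1)^{|x_i\smallsetminus wx_i|}=(-1)^{\#\{\text{negative cycles of $w$ in $V_i$}\}}.
\end{equation}
These $k$ characters generate $X(H)$.

\begin{lem}\label{zero}
The group $H^\circ$ acts irreducibly on $V_0$. Its image in $\SO(V_0)$ is a product of adjoint simple groups, and $V_0$ is a tensor product of representations of these groups, each of odd dimension at least $3$. An element of $H$ which normalizes every simple factor acts on $V_0$ as $\pm h_0$ for some $h_0\in H^\circ$.
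\end{lem}

\begin{proof}
The restriction of $V$ to $H^\circ$ is multiplicity free, and exactly one of its constituents has a zero weight. That constituent is $H$-stable and self-dual, so it equals $V_0$. Its dimension is odd. By Schur's lemma the image of $H^\circ$ in $\SO(V_0)$ has trivial center, which gives the product decomposition.

Each tensor factor is self-dual, has odd dimension, and has weights of multiplicity one. The irreducible representations of simple groups with the last property are listed in \cite[Theorem 4.6.3]{How}. The self-dual ones of odd dimension in that list are the representations of $\mathrm{PGL}_2$, the standard representations of odd orthogonal groups, and the $7$-dimensional representation of $\mathrm{G}_2$. None of these groups has an outer automorphism, so the last assertion follows from Schur's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{group}]
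(1) Here $V=V_0$. Let $m_d$ be the number of tensor factors of dimension $d$. Since $-1\notin\SO(V)$, Lemma \ref{zero} embeds $H/H^\circ$ in the product of the symmetric groups $S_{m_d}$. An elementary abelian $2$-quotient of a subgroup of $S_m$ has rank at most $\lfloor m/2\rfloor$, by \cite{KP}. Filtering $H/H^\circ$ by the kernels of the successive projections, we find that $Y(H)$ has rank at most $\sum_d\lfloor m_d/2\rfloor$. The square of $\prod_d d^{\lfloor m_d/2\rfloor}$ divides $N$, so this sum is at most $e(N)$.

(2) Let $W^+$ and $W_Y$ be the common kernels in $W$ of $X(H)$ and of $Y(H)$. By Lemma \ref{signed} the stabilizer of $x$ lies in $W_Y$, and so
\begin{equation}
[Y(H):X(H)]=[W^+:W_Y]=\frac{|W^+x|}{|W_Yx|}.
\end{equation}
There are $2^n$ ways to choose one weight from each pair, and \eqref{det} imposes $k$ independent parity conditions on the members of $W^+x$. Thus $|W^+x|\leq2^{n-k}$.

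If $n_0>0$, the sum of the weights in $x_0$ is a non-zero weight of a semisimple group, so it is moved by $W^\circ$. As $W^\circ\subset W_Y$, we then have $|W_Yx|\geq2$. This proves the claim unless exactly one $n_i$ is non-zero. If $n_0=n$, it follows from (1), because $e(N)\leq\log_9N\leq n-2$.

It remains to exclude the case where $n_1=n$ and the index is $2^{n-1}$. In that case $W^+x$ consists of all $2^{n-1}$ sign choices with the parity of $x$. The normal subgroup $W_Y$ fixes $x$, and hence fixes each of them. For $n\geq3$ these sign vectors span $\R^n$, so $W_Y=1$. It follows that $W$ is an elementary abelian $2$-group and that $H^\circ=T$.

By the minimality of $V_1$, the group $W$ is transitive on the $n$ pairs. As $W$ is abelian, an element which negates one $e_i$ must be $-1$. Every other non-trivial element is an involution without negative cycles, and so would lie in $W_Y$ by Lemma \ref{signed}. Hence $W\subset\{\pm1\}$, which contradicts transitivity.

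(3) Suppose that $\omega\in Y(H)$ is not in $X(H)$, and choose $w\in W^+$ with $\omega(w)=-1$. The dimension of $V_0$ is $1$ or a prime. By Lemma \ref{zero}, we may multiply $w$ by an element of $W^\circ$ so that it fixes the weights of $V_0$. Passing to an odd power, we may also assume that its order is a power of $2$.

If $w$ had no negative cycles it would be an involution, as $n\leq3$, contrary to Lemma \ref{signed}. So $w$ has a negative cycle, say in $V_1$. Then $V_1$ is irreducible, and by \eqref{det} the element $w$ has exactly two negative cycles in $V_1$. In particular $n_1$ is $2$ or $3$.

We claim that $W$ is transitive on the pairs of weights of $V_1$. The $H^\circ$-constituents of $V_1$ are permuted transitively by $H$. Let $d$ be their common dimension. If $d\leq2$, then $W^\circ$ is transitive on the weights of each constituent. The same holds if $d=\dim V_1$, because $\SO_4$ and $\SO_6$ have no proper connected irreducible subgroups. If $d=3$, the two constituents have no zero weight and so are isotropic. An element exchanging them has determinant $-1$ on $V_1$. So $w$ would preserve both and have no negative cycle, which is absurd. This proves the claim.

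Suppose that $n_1=3$. Then $W^+$ is a subgroup of $W(D_3)\cong S_4$ containing an element of order $3$. The elements of $S_4$ with negative cycles are the double transpositions and the $4$-cycles, so $W^+$ is $A_4$ or $S_4$. The group $A_4$ has no non-trivial quadratic character. The group $S_4$ is generated by transpositions, on which $\omega$ is trivial by Lemma \ref{signed}. Either way we contradict $\omega(w)=-1$.

Suppose that $n_1=2$, and let $\pm e_1,\pm e_2$ be the weights of $V_1$. Then $w$ negates $e_1$ and $e_2$, and it fixes $e_3$ if $n=3$. Let $u\in W$ exchange the two pairs of $V_1$. Its square is $1$ or $w$, and $\omega(u^2)=1$, so $u^2=1$. If $n=2$, or if $u$ fixes $e_3$, then $u$ and $uw$ are involutions without negative cycles, which gives $\omega(w)=1$. So $n=3$, and every such $u$ is an involution negating $e_3$. There are only two signed permutations of this kind, and therefore
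\begin{equation}
W=\{1,w,u,uw\}.
\end{equation}
The element $w$ is not in $W^\circ$, since $\omega(w)=-1$. Each of $u$ and $uw$ negates both $e_3$ and one of the non-zero characters $e_1\pm e_2$. These lie in different eigenspaces of $w$, so neither $u$ nor $uw$ is a reflection of $T$. Thus $W^\circ=1$ and $H^\circ=T$. Every weight is $W$-conjugate to its negative, but $-1\notin W$. This contradicts \textbf{(CM)}.
\end{proof}

\section{Examples and discussion of assumptions}\label{examplesec}

We now construct the representations promised in Theorems \ref{mainA} and \ref{mainB}. We then comment on the scope of the results.

\subsection{Examples of general type}

The proof of Proposition \ref{group}(1) shows that a self-twist of a form of general type must come from a Galois action permuting tensor factors. So we look for a tensor product of Asai representations. To prove it automorphic over $F$ itself, we arrange for its reduction to be induced from a character, which is a standard starting point for automorphy lifting. We need two published results, which we state in the cases used here. Potential diagonalizability is defined in \cite[\S1.4]{BLGGT}.

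\begin{thm}[{\cite[Theorem 3.4 and Remark 3.2]{PTan}}]\label{lift}
Let $M$ be totally real, let $d\geq3$ be odd and let $\ell>2d$. Let $\bar r:\Gamma_M\to\GSpin_d(\overline{\mathbb{F}}_\ell)$ be continuous. Assume that, in the standard representation, $\bar r$ is irreducible on $\Gamma_{M(\zeta_\ell)}$ and each complex conjugation has eigenspaces of dimensions $(d\pm1)/2$. Let $\theta$ be a geometric lift of the Clifford norm of $\bar r$. Let $S$ be a finite set of finite places containing those above $\ell$ and those where $\bar r$ or $\theta$ ramifies.

For each $w\in S$ let $r_w$ be a local lift with Clifford norm $\theta$. For $w\mid\ell$, assume that $r_w$ is potentially crystalline and that its standard representation is potentially diagonalizable with distinct Hodge--Tate weights.

Then $\bar r$ has a lift with Clifford norm $\theta$ which is unramified outside $S$ and which, at each $w\in S$, lies on an irreducible component through $r_w$ of the generic fiber of the local lifting ring. For $w\mid\ell$ this ring is the potentially crystalline one with the type and weights of $r_w$.
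\end{thm}

\begin{thm}[{\cite[Theorem 4.2.1]{BLGGT}}]\label{alt}
Let $M$ be an imaginary CM field, let $N$ be odd, and let $\ell\geq2(N+1)$ with $\zeta_\ell\notin M$. Let $\rho$ and $\rho'$ be conjugate self-dual $N$-dimensional $\ell$-adic representations of $\Gamma_M$. Assume that they are unramified almost everywhere, and potentially diagonalizable with distinct Hodge--Tate weights above $\ell$. Assume that their reductions are isomorphic and irreducible on $\Gamma_{M(\zeta_\ell)}$. If $\rho'$ is automorphic, then so is $\rho$.
\end{thm}

We also record a standard consequence of class field theory:

\begin{lem}\label{cft}
Let $M$ be a totally real field.
\begin{enumerate}
\item Let $d\geq3$ be odd and let $M'$ be a number field. There are infinitely many primes $\mathfrak q$ of $M$, lying over rational primes which split completely in $M'$, for which $M$ has a cyclic extension of degree $d$ totally ramified at $\mathfrak q$ and unramified elsewhere.
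\item Let $R$ be a set of real places. There are infinitely many primes $\mathfrak p$ of degree one for which $M$ has a quadratic character ramified exactly at $R\cup\{\mathfrak p\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a finite set $S$ of places, containing the real ones, such that the group $J=\prod_{w\in S}M_w^\times\times\prod_{w\notin S}\mathcal O_w^\times$ surjects onto the idele class group. The kernel is the group $U$ of $S$-units.

For (1), take $\mathfrak q\notin S$ above a prime which splits completely in $M'M(\zeta_d,U^{1/d})$. A character of order $d$ of the residue field at $\mathfrak q$ is then trivial on $U$.

For (2), take an odd prime $\mathfrak p\notin S$ of degree one whose Frobenius in $M(\sqrt U)/M$ is the product of the complex conjugations at the places in $R$. The product of the sign characters at $R$ and the quadratic residue symbol at $\mathfrak p$ is then trivial on $U$.
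\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}(2)]
Write $N=d_0d_1^2\cdots d_j^2$ with $d_1,\ldots,d_j\geq3$. If $d_0=1$, all representations with index $0$ below are taken to be trivial and no choices are made for that index. Put $E_0=F$. Choose totally real quadratic extensions $E_1,\ldots,E_j$ of $F$ whose characters $\omega_1,\ldots,\omega_j$ are independent, and let $E$ be their compositum. We write $\As$ for tensor induction from $\Gamma_{E_i}$ to $\Gamma_F$. It takes orthogonal representations to orthogonal representations.

\medskip
\emph{Step 1: the residual representation.}
By Lemma \ref{cft}(1), choose cyclic extensions $L_i/E_i$ of degree $d_i$, each totally ramified at one prime $\mathfrak q_i$ and unramified elsewhere. We take the rational primes $q_i$ below them to be odd, distinct and completely split in $E$. Let $L$ be the compositum of $E$, the $L_i$ and their conjugates over $F$. It is totally real. The inertia groups above the $\mathfrak q_i$ and their conjugates show that
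\begin{equation}\label{galLE}
\Gal(L/E)\cong\Z/d_0\times\prod_{i=1}^j(\Z/d_i)^2,
\end{equation}
a group of order $N$.

By Lemma \ref{cft}(2), choose a quadratic character $\chi_i$ of $L_i$ which is ramified at exactly $(d_i-1)/2$ of the places above each real place of $E_i$, and at a single finite prime $\mathfrak p_i$, of degree one. We take the rational primes $p_i$ below the $\mathfrak p_i$ to be odd, distinct and unramified in $L$. Define
\begin{equation}
\sigma_i:=\Ind_{L_i}^{E_i}\chi_i\otimes\det\bigl(\Ind_{L_i}^{E_i}\chi_i\bigr):\Gamma_{E_i}\to\SO_{d_i}(\Z).
\end{equation}
This representation takes values in signed permutation matrices, and complex conjugations have eigenspaces of dimensions $(d_i\pm1)/2$. For $i\geq1$, every finite place at which $\sigma_i$ ramifies is split over $F$.

Put $\sigma=\sigma_0\otimes\As\sigma_1\otimes\cdots\otimes\As\sigma_j$. By \eqref{galLE} we have $\sigma|_{\Gamma_E}\cong\Ind_L^E\chi$ for a quadratic character $\chi$ of $L$. Up to a common twist, the $N$ conjugates of $\chi$ are the products obtained by choosing one conjugate of the relevant $\chi_i$ from each of the $2j+1$ tensor factors.

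The conjugates of $\chi_i|_{\Gamma_L}$ are indexed by the $F$-embeddings $L_i\to L$. As $\mathfrak p_i$ has local degree one, a prime of $L$ pulls back to $\mathfrak p_i$ under at most one such embedding. So each conjugate of each $\chi_i$ ramifies at a prime of $L$ where none of the others does. The $N$ conjugates of $\chi$ are therefore distinct.

Let $K=\Q(\sqrt{-1})$. Choose a prime $\ell>2(N+1)$, different from the $p_i$ and $q_i$, which splits completely in $LK$ and in the fields cut out by the $\sigma_i$. The extension $EK(\zeta_\ell)/E$ is unramified above the $p_i$ and $q_i$, so the two arguments with inertia groups remain valid over $EK(\zeta_\ell)$. Hence the reduction $\bar\sigma$ modulo $\ell$ is absolutely irreducible on $\Gamma_{EK(\zeta_\ell)}$. The same follows for each of its tensor factors $\bar\sigma_i$.

\medskip
\emph{Step 2: lifting the factors.}
Let $v\mid\ell$ be a place of $F$. List the place $v$ of $E_0$, then the two places of $E_1$ above $v$, and so on up to $E_j$. Attach to these $2j+1$ places the numbers $d_0,d_1,d_1,\ldots,d_j,d_j$. For $w$ in the list, let $a_w$ be the product of the numbers attached to the places preceding $w$. It is odd.

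We claim that $\bar\sigma_i$ has a lift $\rho_i:\Gamma_{E_i}\to\SO_{d_i}(\Ql)$ with the following properties, where $c_i=(d_i-1)/2$:
\begin{itemize}
\item it is unramified at every finite $w\nmid\ell$ at which $\sigma_i$ is unramified;
\item at every $w\mid\ell$ it is potentially diagonalizable, with Hodge--Tate weights $a_wc$ for $-c_i\leq c\leq c_i$.
\end{itemize}

By Tate's theorem that $H^2(\Gamma_{E_i},\Q/\Z)=0$, we can lift $\bar\sigma_i$ to a homomorphism $\bar r$ into $\GSpin_{d_i}(\overline{\mathbb F}_\ell)$. Let $\kappa$ be the pro-$\ell$ part of the cyclotomic character, and put $b=c_i(c_i+1)/2$. Let $\theta$ be $\kappa^b$ times the Teichm\"uller lift of the Clifford norm of $\bar r$. The map $\GSpin_{d_i}\to\SO_{d_i}\times\mathbb G_m$ is an isogeny of degree $2$ and $\ell$ is odd. So lifts of $\bar r$ with Clifford norm $\theta$ correspond bijectively to lifts of $\bar\sigma_i$, both locally and globally.

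Let $w\mid\ell$. There $\bar r$ is central. Consider a cocharacter of $\SO_{d_i}$ with weights $a_wc$ for $|c|\leq c_i$. The sum of its positive weights is $a_wb\equiv b\pmod 2$, so it lifts to a cocharacter $\mu_w$ of $\GSpin_{d_i}$ with Clifford norm $z\mapsto z^b$. We take $r_w$ to be $\mu_w\circ\kappa$ times the Teichm\"uller lift of $\bar r$ at $w$. It is potentially crystalline, and its standard representation is a sum of characters.

At the remaining places $w$ where $\bar r$ ramifies, we take the lift $r_w$ corresponding to $\sigma_i$. Since $\sigma_i$ has finite image, local duality gives $H^2(\Gamma_{E_{i,w}},\mathrm{ad}\,\sigma_i\otimes\Ql)=0$. So $r_w$ is a smooth point of the generic fiber, which has dimension $\dim\SO_{d_i}$ there. If $\sigma_i$ is unramified at $w$, the unramified lifts of $\bar\sigma_i$ form a closed irreducible family of this dimension. They are thus the only component through $r_w$. Theorem \ref{lift} now proves the claim.

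\medskip
\emph{Step 3: automorphy.}
Let $\delta$ be the determinant of $\rho_0\otimes\As\rho_1\otimes\cdots\otimes\As\rho_j$. It is a quadratic character which is trivial on $\Gamma_E$. Put
\begin{equation}
\rho:=\delta\otimes\rho_0\otimes\As\rho_1\otimes\cdots\otimes\As\rho_j:\Gamma_F\to\SO_N(\Ql).
\end{equation}
At each $v\mid\ell$ this is a tensor product of potentially diagonalizable representations, and so is potentially diagonalizable. Its Hodge--Tate weights are the integers from $-n$ to $n$, each occurring once. Indeed, the choice of the $a_w$ writes each of these integers in a balanced mixed-radix expansion.

Choose an algebraic Hecke character $\xi_0$ of the CM field $LK$, of motivic weight zero, whose exponents at the complex embeddings are pairwise distinct. Let $\xi$ be a positive power of $\xi_0/\xi_0^c$ whose $\ell$-adic avatar has trivial reduction, and put $\rho'=\Ind_{LK}^{EK}(\chi\xi)$. This representation is conjugate self-dual and potentially diagonalizable, with distinct Hodge--Tate weights. Its reduction is $\bar\sigma|_{\Gamma_{EK}}=\bar\rho|_{\Gamma_{EK}}$. As $LK/EK$ is abelian, $\rho'$ is automorphic by \cite{AC}.

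By Theorem \ref{alt}, the restriction $\rho|_{\Gamma_{EK}}$ is automorphic. By solvable descent (see \cite[Lemma 2.2.2]{BLGGT}), $\rho$ itself comes from a regular algebraic cuspidal representation $\Pi$ of $\GL_N(\A)$. We normalize $\Pi$ to be self-dual with trivial central character. By \cite[Theorem 2.1.1]{BLGGT} it is everywhere tempered, and for finite $v\nmid\ell$ its local parameter $\phi_v$ is given by the Frobenius semisimplification of $\rho|_{\Gamma_{F_v}}$.

Thus $\Pi$ is a generic Arthur parameter for $G$, with $S_\Pi=1$ and $X(\Pi)=1$. Every member of its global packet is discrete. At each real place the local packet consists of the discrete series with infinitesimal character $(n,\ldots,1)$. We choose a member $\pi$ which is holomorphic at all real places, and extend it to a discrete $\tpi$ by Theorem \ref{xu}(3). Then $\tpi$ is holomorphic of weight $n+1$ and satisfies \textbf{(GT)}, and $m(\tpi)=|Y(\tpi)|$ by Theorem \ref{xu}(1).

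\medskip
\emph{Step 4: the self-twists.}
We show that $Y(\tpi)=\langle\omega_1,\ldots,\omega_j\rangle$. Fix $i\geq1$ and a place $v$. If $v$ splits in $E_i$, then $\omega_{i,v}$ is trivial and there is nothing to check.

Otherwise $v$ is finite and prime to $\ell$, and $\rho_i$ is unramified at the place $w$ above $v$. The semisimple part of $\rho_i(\mathrm{Frob}_w)$ lies in a maximal torus of $\SO_{d_i}$, so it preserves a non-degenerate plane $P$. Hence $\phi_v$ has the non-degenerate subrepresentation
\begin{equation}
U=\As(P)\otimes\phi',
\end{equation}
where $\phi'$ is the odd-dimensional orthogonal parameter coming from the other factors of $\rho$.

The Weil group of $E_{i,w}$ acts on $\As(P)=P\otimes P$ with determinant $1$. An element outside this subgroup acts by the flip composed with a tensor product of isometries, and so has determinant $-1$. Therefore
\begin{equation}
\det U=\omega_{i,v}^{\dim\phi'}(\det\phi')^4=\omega_{i,v}.
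\end{equation}
By Theorem \ref{xu}(2), twisting by $\omega_{i,v}$ fixes $\tpi_v$. Since this holds at every place, $\omega_i\in Y(\tpi)$.

Conversely, let $\omega\in Y(\tpi)$. Let $\Delta$ be the image of $\Gamma_E$ in the product of the $2j+1$ groups $\SO_{d_i}(\Z)$ under the tensor factors of $\sigma$. On the kernel of $\Gamma_E\to\Delta$ the reduction of $\rho$ is trivial, so $-1$ is not an eigenvalue there. By Lemma \ref{cheb}, $\omega|_{\Gamma_E}$ factors through $\Delta$.

Now $\Delta$ is an extension of the odd order group \eqref{galLE} by a group $A$ of tuples of diagonal sign matrices of determinant $1$. A sign matrix of odd size and determinant $1$ which is invariant under a cyclic permutation of all coordinates is the identity. So $A$ has no non-trivial invariants, and since the orders are coprime, it has no non-trivial coinvariants. Hence $\Delta$ has no non-trivial quadratic character, and $\omega$ is trivial on $\Gamma_E$. We conclude that $m(\tpi)=2^j$.
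\end{proof}

\subsection{Endoscopic examples}

The examples for Theorem \ref{mainB} are built from Hecke characters. They rest on the fact that every non-trivial subgroup of the quaternion group $Q_8$ contains its center.

\begin{proof}[Proof of Theorem \ref{mainB}(2)]
Choose distinct primes $p\equiv q\equiv1\pmod4$, unramified in $F$, with $p$ a square modulo $q$. The quaternion algebras $(p,q)$, $(p,-1)$ and $(q,-1)$ over $\Q$ are split. By Witt's criterion, there is a $Q_8$-extension $\Q(\sqrt p,\sqrt q,\sqrt\alpha)$ of $\Q$. Replacing $\alpha$ by $-\alpha$ if necessary, we make it a CM field. Its compositum $K_0$ with $F$ is a CM field with $\Gal(K_0/F)=Q_8$.

Let $m=\lfloor n/2\rfloor$, and let $q_1,q_2,\ldots$ be distinct odd primes unramified in $K_0$. Put
\begin{equation}
K_i=F(\sqrt p,\sqrt{-q_i})\qquad(1\leq i\leq m-2).
\end{equation}
If $n$ is odd, put also $K_{m-1}=F(\sqrt{-q_{m-1}})$ and let $\eta$ be its quadratic character. If $n$ is even, let $\eta=1$. The fields $K_i$ are CM and Galois over $F$, and their degrees add up to $2n$. Let $L$ be their compositum and let $Y=\Hom(\Gal(L/F),\{\pm1\})$. Then $\Gal(L/F)\cong Q_8\times(\Z/2)^{n-m-2}$, and
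\begin{equation}\label{index}
[Y:\langle\eta\rangle]=2^m.
\end{equation}
Fix a finite place $v_0$, unramified in $L$, whose Frobenius is complex conjugation.

Write $K_i^+$ for the maximal totally real subfield of $K_i$. For any finite set of places $w$ which are non-split in $K_i/K_i^+$, the compact group $\prod_wK_{i,w}^\times/K_{i,w}^{+\times}$ embeds in $\A_{K_i}^\times/K_i^\times\A_{K_i^+}^\times$. So we can choose characters $\xi_i$ of the latter groups with the following local components:
\begin{itemize}
\item The $n$ components above a real place $v$ are $(z/\bar z)^{k_{v,a}-a}$ for $1\leq a\leq n$, in any order.
\item We have $\xi_{i,w}=1$ if $w$ is finite, is non-split in $K_i/K_i^+$, and lies above a place which ramifies in $L/F$.
\item The $n$ components above $v_0$ and their inverses are $2n$ distinct characters of the unramified quadratic extension of $F_{v_0}$.
\end{itemize}

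The representation $\Ind_{K_i}^F\xi_i$ of the Weil group is irreducible because of its infinity type. It is orthogonal because $\xi_i$ is trivial on $\A_{K_i^+}^\times$. For the same reason, its determinant is that of the regular representation of $\Gal(K_i/F)$. This is trivial unless $K_i$ is quadratic, in which case it is $\eta$. Repeated quadratic automorphic induction (see \cite{AC} and \cite{Hen}) shows that $\Ind_{K_i}^F\xi_i$ corresponds, at all places, to a cuspidal representation. Hence
\begin{equation}
\phi:=\eta\oplus\bigoplus_i\Ind_{K_i}^F\xi_i
\end{equation}
is a generic Arthur parameter for $G$, with bounded localizations and with $X(\phi)=\langle\eta\rangle$.

The parameter $\phi_{v_0}$ is a multiplicity-free sum of irreducible orthogonal representations. So $S_\phi$ injects into its component group, and every character of the latter is realized in the local packet (see \cite[Theorem 1.5.1]{Art13}). We may therefore take $\pi_v$ holomorphic at every real place and adjust $\pi_{v_0}$ so that $\langle-,\pi\rangle=1$. By Theorem \ref{xu}(3), this gives a discrete $\tpi$ with parameter $\phi$ which is holomorphic of weight $k$. By Theorem \ref{xu}(1) and \eqref{index}, it suffices to prove that $Y(\tpi)=Y$.

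The Galois representation attached to $\tpi$ in \S\ref{uppersec} is the $\ell$-adic avatar of $\phi$. It is diagonal on $\Gamma_L$, so $\Gamma_L$ has trivial image in $W$. By \eqref{YinY} and Lemma \ref{signed}, we have $Y(\tpi)\subset Y$.

For the reverse inclusion, fix a place $v$. Let $A_v$ be the group generated by the determinants of the non-degenerate subrepresentations of $\phi_v$. By Theorem \ref{xu}(2), it is enough to show, for each $i$, that $A_v$ contains every quadratic character of the decomposition group $D\subset\Gal(K_i/F)$ at a place $w\mid v$.

Suppose first that $D$ contains complex conjugation. Then $U=\Ind_{K_{i,w}}^{F_v}\xi_{i,w}$ is a non-degenerate subrepresentation of $\phi_v$. If $D$ is cyclic, then $\det U$ is the determinant of the regular representation of $D$, which is its only non-trivial quadratic character. If $D$ is not cyclic, then $v$ is finite and ramified, so $\xi_{i,w}=1$. In that case $U$ is the regular representation of $D$, and it contains each quadratic character as a non-degenerate line.

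This settles the case of $K_0$ and that of a quadratic $K_i$, since there $D$ is trivial or contains complex conjugation. In particular $A_v$ contains the localization of the character of $F(\sqrt p)/F$. Finally, if $K_i$ is biquadratic and $D$ does not contain complex conjugation, then $D$ embeds in $\Gal(F(\sqrt p)/F)$. Its characters are powers of the one just obtained, and the proof is complete.
\end{proof}

\subsection{Discussion of the assumptions}

Our arguments, like those of \cite{Xu18} and \cite{KS}, rest on the classification in \cite{Art13}. Results which that book left to later work are proved in \cite{AGIKMS} and \cite{HD}.

A cuspidal representation with a Steinberg component satisfies \textbf{(GT)}. Theorem \ref{mainA} thus says that the Steinberg hypothesis of \cite[Theorem B]{KS} can be weakened to \textbf{(GT)} exactly when $2n+1$ is squarefree. By Theorem \ref{mainB}, it can be dropped altogether exactly when $n\leq3$.

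The two bounds in Theorem \ref{mainB} agree for $n=4$, where the largest multiplicity is $4$. For $n\geq5$ we have shown only that the largest multiplicity lies between $2^{\lfloor n/2\rfloor}$ and $2^{n-2}$. Condition \textbf{(Reg)} is used both for the existence of Galois representations and for \textbf{(MF)}, and we prove no upper bound without it.

\end{document}
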